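\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{assumption}{Assumptions}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\K{\mathcal{K}}
\def\Div{\operatorname{div}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{Harmonic Maps with Constant Boundary Value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A harmonic map which is constant on the boundary of a contractible surface, or of a starshaped Euclidean domain, is constant.
We determine all compact Riemannian manifolds of dimension $n\geq3$ on which this holds for every target.
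They are exactly the manifolds carrying an outward pointing vector field that gives the Pohozaev identity a sign.
On every other manifold we construct a nonconstant smooth harmonic map with constant boundary value.
As a consequence, constancy fails on Euclidean domains diffeomorphic to a ball in every dimension $n\geq3$.
It also fails on all large geodesic balls of a certain Cartan--Hadamard three-manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The constant boundary value problem asks whether a harmonic map which sends the whole boundary of its domain to one point must be constant.
For harmonic functions the maximum principle settles the matter.
For curved targets the answer depends on the domain, and the standard tool is an integral identity of Pohozaev type \cite{Po}.
This paper shows that the identity gives the complete answer.

Throughout, $(M^n,g)$ is a smooth compact connected Riemannian manifold with nonempty boundary and outward unit normal $\nu$.
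Harmonic maps are smooth up to the boundary.
We say that $M$ has the \emph{constancy property} if every harmonic map $u:M\to(N,h)$, into any Riemannian manifold, for which $u(\p M)$ is a single point is constant.
In dimension two a topological hypothesis suffices \cite{Le}.

\begin{theoremalph}[Lemaire]\label{thm:lemaire}
Every contractible compact surface has the constancy property.
\end{theoremalph}

In higher dimensions the basic result \cite{KW} has a geometric hypothesis instead.

\begin{theoremalph}[Wood, Karcher--Wood]\label{thm:kw}
Every smooth compact starshaped domain in $\R^n$, $n\geq3$, has the constancy property.
\end{theoremalph}

Further Euclidean domains were treated by Chou--Zhu \cite{CZ} and by Zhang \cite{Zh}, whose examples include noncontractible ones.
Geodesic balls in Cartan--Hadamard manifolds were treated under pinching assumptions on the curvature; see \cite{KW,Xi}.
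Weakly harmonic maps with singularities behave differently \cite{Ri,Zi} and are not considered here.

These results give sufficient conditions, and they leave three questions.
Which manifolds have the constancy property?
Does Theorem \ref{thm:lemaire} extend to contractible domains in $\R^n$?
Is nonpositive curvature, without pinching, enough for geodesic balls?
To our knowledge none of them has been answered, and we answer all three.

\medskip

To state the main result, define for a symmetric two-tensor $G$ and a vector field $X$
\[
T(G)=\tfrac12(\tr G)\,g-G,\qquad e(X)=\tfrac12\mathcal L_Xg,\qquad S(X)=T(e(X)).
\]
Thus $S(X)\geq0$ says that no eigenvalue of $e(X)$ exceeds the sum of the others.
We call $X$ a \emph{Pohozaev field} if it satisfies the following.

\begin{assumption}\label{ass}
Let $X$ be an $L^1$ vector field on $M$.
\begin{enumerate}[(i)]
\item In the interior of $M$, the distribution $S(X)$ is a finite measure with values in the nonnegative symmetric tensors;
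\item $\gen{X,\nu}\geq0$ almost everywhere on $\p M$;
\item $\int_{\p M}\gen{X,\nu}>0$.
\end{enumerate}
\end{assumption}

For $n\geq3$, condition (i) implies that $X$ has an $L^1$ trace on $\p M$, so that (ii) and (iii) make sense.
The position vector field on a starshaped domain is the model example.

\begin{theorem}\label{thm:main}
Let $n\geq3$. Then $M$ has the constancy property if and only if it carries a Pohozaev field.
If it carries none, then there are an integer $L$, a smooth metric $h$ on $\mathbb S^L$ and a harmonic map $u:M\to(\mathbb S^L,h)$ which sends $\p M$ to a point and embeds the interior of $M$.
\end{theorem}

Sufficiency is the classical argument, carried out for rough vector fields.
The new part is the converse.
It turns the existence of a harmonic map into a linear question, which can be decided in examples.

For the first application write points of $\R^n$ as $(x',z)\in\R^{n-1}\times\R$ and put $\rho=|x'|$.
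A \emph{domain of revolution} is a smooth compact connected domain invariant under the action of $O(n-1)$ on $x'$.
Its \emph{meridian section} is its image in the half-plane $\{(\rho,z):\rho>0\}$.

\begin{theorem}\label{thm:vase}
Let $M\subset\R^n$, $n\geq3$, be a domain of revolution.
Suppose that at some boundary point with $\rho>0$ we have $\nu=-\p_\rho$, and that the meridian section is concave there, with nonzero boundary curvature.
Then $M$ does not have the constancy property.
\end{theorem}

The hypothesis holds on the inner wall of a vase, such as $\{1\leq|x|\leq2,\ z\leq\frac12\}$ with its edges rounded off.
It also holds for the unit ball with an arbitrarily small flask shaped cavity opening at the north pole.
Both domains are diffeomorphic to a closed ball, which gives the following.

\begin{corollary}\label{cor:ball}
For every $n\geq3$ there is a domain in $\R^n$, diffeomorphic to a closed ball, which carries a nonconstant harmonic map with constant boundary value.
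It may be chosen to agree with the unit ball outside any given neighborhood of a boundary point.
\end{corollary}

The third question also has a negative answer.

\begin{theorem}\label{thm:hadamard}
There are a smooth complete simply connected three-manifold of nonpositive sectional curvature and a compact subset $Q$ of it such that no smooth compact connected domain containing $Q$ has the constancy property.
In particular, the property fails on all sufficiently large geodesic balls about any given point.
\end{theorem}

We stress that the target metric in these results is constructed from the domain.
We do not decide whether Corollary \ref{cor:ball} holds for a prescribed target such as the round two-sphere.

\medskip

We lastly mention the origins of the methods.
The stress-energy tensor $T(u^*h)$ of a harmonic map is due to Baird--Eells \cite{BE}, and Pohozaev identities for general vector fields are standard \cite{KW,PS}.
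Using the Hahn--Banach theorem to obtain a geometric alternative goes back to Sullivan \cite{Su}.
The duality between stresses and fields of bounded deformation comes from plasticity \cite{Te}.
What we add is that the resulting stress can be deformed into the stress-energy tensor of a map which collapses the boundary to a point of a smooth target.

The paper is organized as follows.
Section \ref{sec:prelim} collects the analytic tools, and Section \ref{sec:constancy} proves sufficiency.
In Section \ref{sec:stress} we construct a stress-energy tensor on any manifold without a Pohozaev field.
In Section \ref{sec:proof} we realize it by a harmonic map.
Theorems \ref{thm:vase} and \ref{thm:hadamard} are proved in Section \ref{sec:examples}.
Two technical lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

From now on $n\geq3$.
The map $T$ is self-adjoint and invertible, and
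\begin{equation}\label{eq:inverse}
T^{-1}(A)=\frac{\tr A}{n-2}\,g-A,\qquad \tr S(X)=\frac{n-2}{2}\Div X.
\end{equation}
In particular, $S(X)\geq0$ implies $|e(X)|\leq C\Div X$.
Every smooth map $u:M\to(N,h)$, with tension field $\tau(u)$, satisfies \cite{BE}
\begin{equation}\label{eq:stress}
\Div T(u^*h)=-h(\tau(u),du(\cdot)).
\end{equation}

Let $BD(M)$ be the space of $L^1$ vector fields for which $e(X)$ is a finite measure in the interior $M^\circ$.
We use the following standard facts \cite{Te}. They transfer to manifolds because, in coordinates, $e(X)$ differs from its Euclidean counterpart by terms of order zero.
\begin{enumerate}[(a)]
\item $BD(M)$ embeds in $L^{n/(n-1)}$, and compactly in $L^1$. This also holds for $n=2$. Consequently $\inf_K\|X-K\|_{L^1}\leq C\int|e(X)|$, the infimum being over Killing fields.
\item There is a bounded trace operator $BD(M)\to L^1(\p M)$. At almost every boundary point $x$, the average of $|X-X(x)|$ over $B_r(x)\cap M$, computed in a chart, tends to zero with $r$.
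\item For every smooth symmetric tensor $A$,
\begin{equation}\label{eq:green}
\int_{M^\circ}\gen{A,e(X)}=-\int_M\gen{\Div A,X}+\int_{\p M}\gen{A\nu,X}.
\end{equation}
\end{enumerate}

Let $\K$ be the finite dimensional space of Killing fields of $M$, with no boundary condition imposed.
Let $d$ be the distance to $\p M$, and fix $\delta>0$ so that $\{d\leq\delta\}$ is a smooth collar.
Put $M_s=\{d\geq s\}$, with outward normal $\nu_s$.
The next lemma is the traction problem of linear elasticity.

\begin{lemma}\label{lem:traction}
Fix $p>n$. There are $s_0\in(0,\delta)$ and $C>0$ with the following property.
Let $0\leq s\leq s_0$, and let $f$ and $\vartheta$ be smooth vector fields on $M_s$ and along $\p M_s$ such that
\[
\int_{M_s}\gen{f,K}+\int_{\p M_s}\gen{\vartheta,K}=0\quad\text{for all }K\in\K.
\]
Then there is a smooth symmetric tensor $A$ on $M_s$ with
\[
-\Div A=f,\qquad A\nu_s=\vartheta,\qquad \|A\|_{C^0}\leq C\big(\|f\|_{L^p}+\|\vartheta\|_{C^1}\big).
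\]
If the data depend smoothly on $s$, then $A$ may be chosen smooth in $(s,x)$.
\end{lemma}

The following lemma is needed only for Theorem \ref{thm:hadamard}.

\begin{lemma}\label{lem:ucp}
Let $X\in BD(M)$ satisfy $S(X)\geq0$.
If $X$ vanishes on a nonempty open set, then $X=0$.
\end{lemma}

\section{The Pohozaev Identity}\label{sec:constancy}

\begin{proposition}\label{prop:constancy}
If $M$ carries a Pohozaev field, then it has the constancy property.
\end{proposition}

\begin{proof}
Let $X$ be a Pohozaev field and let $u$ be harmonic with $u(\p M)=\{y_0\}$.
On $\p M$ we have $u^*h=|\p_\nu u|^2\,\nu\otimes\nu$, so $T(u^*h)\nu=-\frac12|\p_\nu u|^2\nu$.
By \eqref{eq:stress} and \eqref{eq:green},
\[
\int_{M^\circ}\gen{u^*h,S(X)}+\frac12\int_{\p M}|\p_\nu u|^2\gen{X,\nu}=0.
\]
Both integrands are nonnegative.
By Assumptions \ref{ass}(iii), $\p_\nu u$ vanishes on a subset of $\p M$ of positive measure.

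Let $x_0$ be a density point of that subset, and use coordinates on $N$ centered at $y_0$.
The smooth function $\p_\nu u$ on $\p M$ vanishes to infinite order at $x_0$.
The boundary is noncharacteristic, so the equation determines the Taylor series of $u$ at $x_0$ from that of its Cauchy data.
Hence $u$ vanishes to infinite order at $x_0$.

In Fermi coordinates, extend $g$ evenly and $u$ oddly across $\p M$.
The extended metric is Lipschitz.
The extended map is $C^{1,1}$ and satisfies $|\Delta u|\leq C|\nabla u|$ near $x_0$.
Strong unique continuation holds for such systems of inequalities with a Lipschitz metric \cite{AKS}, so $u=y_0$ near $x_0$.
A harmonic map which is constant on an open set is constant \cite{Sa}.
\end{proof}

\section{Stress-Energy Tensors}\label{sec:stress}

In this section we assume that $M$ carries no Pohozaev field.
We first find a positive tensor obeying the conservation law.
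We then replace it near $\p M$ by the pullback metric of a harmonic map into Euclidean space.

\begin{proposition}\label{prop:dual}
There are a smooth positive definite tensor $G_1$ on $M$ and a smooth positive function $b$ on $\p M$ such that
\begin{equation}\label{eq:W}
\Div T(G_1)=0\ \text{ in }M,\qquad T(G_1)\nu=-\tfrac12b\,\nu\ \text{ on }\p M.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the linear space of all smooth solutions $(G,b)$ of \eqref{eq:W}, with no sign condition.
Suppose that $\mathcal W$ misses the cone $\{G>0,\ b>0\}$, which is open in the uniform norm.
By the Hahn--Banach and Riesz theorems there are a nonnegative tensor valued measure $\sigma$ on $M$ and a nonnegative measure $\mu$ on $\p M$, not both zero, such that
\begin{equation}\label{eq:sep}
\int_M\gen{G,\sigma}+\int_{\p M}b\,d\mu=0\quad\text{for all }(G,b)\in\mathcal W.
\end{equation}
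We construct a Pohozaev field from $\sigma$ and $\mu$.

For smooth symmetric $A$ put $\ell(A)=\int_M\gen{T^{-1}A,\sigma}$.
If $\Div A=0$ and $A\nu=0$, then $(T^{-1}A,0)\in\mathcal W$, and so $\ell(A)=0$.
Thus $\ell(A)$ depends only on $\Div A$ and $A\nu$, and Lemma \ref{lem:traction} gives
\[
|\ell(A)|\leq C\big(\|\Div A\|_{L^p}+\|A\nu\|_{C^1}\big).
\]
By the Hahn--Banach theorem there are $X\in L^{p/(p-1)}$ and a distribution $\xi$ on $\p M$ with
\[
\ell(A)=-\int_M\gen{\Div A,X}+\xi(A\nu).
\]
Taking $A$ supported in $M^\circ$ shows that $e(X)=T^{-1}\sigma$ there.
Hence $X\in BD(M)$ and $S(X)=\sigma$ in $M^\circ$.
Subtracting \eqref{eq:green} now gives
\[
\int_{\p M}\gen{T^{-1}A,\sigma}=\xi(A\nu)-\int_{\p M}\gen{A\nu,X}.
\]
Choose $A$ equal to $g-\nu\otimes\nu$ on $\p M$.
The right side vanishes, while $T^{-1}A\geq g/(n-2)$ on $\p M$ by \eqref{eq:inverse}.
Therefore $\sigma$ does not charge $\p M$.

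Let $b$ be any smooth function with $\int_{\p M}b\gen{K,\nu}=0$ for all $K\in\K$.
Lemma \ref{lem:traction} provides $G$ with $(G,b)\in\mathcal W$.
By \eqref{eq:sep} and \eqref{eq:green},
\[
\int_{\p M}b\,d\mu=-\int_{M^\circ}\gen{T(G),e(X)}=\frac12\int_{\p M}b\gen{X,\nu}.
\]
Since $\K$ is finite dimensional, $2\mu$ has density $\gen{X+K,\nu}$ for some $K\in\K$.
Adding a Killing field does not change $S(X)$, so $X+K$ satisfies Assumptions \ref{ass}(i) and (ii).
Finally, by \eqref{eq:inverse} and the divergence theorem,
\[
\int_M\tr\sigma=(n-2)\,\mu(\p M).
\]
As $(\sigma,\mu)\neq0$, both sides are positive, and (iii) holds.
Thus $X+K$ is a Pohozaev field, a contradiction.
\end{proof}

Fix $G_1$ and $b$ as in Proposition \ref{prop:dual}.
By \eqref{eq:green}, $\int_{\p M}b\gen{K,\nu}=0$ for all $K\in\K$.
Call a smooth map $v:\{d\leq\delta\}\to\R^k$ \emph{admissible} if $\Delta v=0$ and $v=0$ on $\p M$.

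\begin{lemma}\label{lem:collar}
For every $\eta>0$ there is an admissible map $v$ such that, with $\beta=|\p_\nu v|^2$,
\begin{enumerate}[(i)]
\item $\|\beta-b\|_{C^1(\p M)}<\eta$;
\item $\int_{\p M}\beta\gen{K,\nu}=0$ for all $K\in\K$;
\item for some $s_1>0$, $v$ is an injective immersion of $\{0<d\leq s_1\}$ into $\R^k\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the normal derivatives of admissible functions are dense in $C^\infty(\p M)$.
Suppose a distribution $\lambda$ annihilates all of them.
Let $\psi$ be harmonic in the collar, with boundary values $\lambda$ on $\p M$ and $0$ on $\{d=\delta\}$.
An admissible function has arbitrary values on $\{d=\delta\}$, so Green's formula shows that the normal derivative of $\psi$ vanishes there.
By unique continuation $\psi=0$, and hence $\lambda=0$.

Let $\iota$ be an embedding of $\p M$ into a Euclidean space.
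By density, choose an admissible map $w=(w_0,w')$ with $-\p_\nu w$ close to $(1,\iota)$ in $C^1$.
We may write $w=d\cdot\tilde w$, where $\tilde w$ is smooth and equals $-\p_\nu w$ on $\p M$.
The map
\[
(w_0,\,w'/w_0)=(d\cdot\tilde w_0,\ \tilde w'/\tilde w_0)
\]
is smooth up to $\p M$.
It is injective on $\p M$ and has injective differential there, so it embeds a thin collar.
Hence $w$ satisfies (iii), and so does every map having a nonzero multiple of $w$ among its components.

Let $\mathcal B$ be the set of functions $|\p_\nu v|^2$ with $v$ admissible and $k$ arbitrary.
It is a convex cone, and its $C^1$ closure contains all smooth positive functions.
Let $\mathcal N=\{\gen{K,\nu}:K\in\K\}$, and let $\Lambda:C^\infty(\p M)\to\mathcal N^*$ be the surjection given by integration.
Then $\Lambda b=0$.
The set
\[
\Lambda\{\beta\in\mathcal B:\|\beta-b\|_{C^1}<\eta/2\}
\]
is convex, and its closure contains a neighborhood of $0$.
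Since $\mathcal N^*$ is finite dimensional, the set itself contains a neighborhood of $0$.
So for small $t>0$ there is an admissible $v'$ with
\[
\big\||\p_\nu v'|^2-b\big\|_{C^1}<\eta/2,\qquad \Lambda|\p_\nu v'|^2=-t^2\Lambda|\p_\nu w|^2.
\]
For $t$ small enough, $v=(v',tw)$ has all three properties.
\end{proof}

We write $g_E$ for the Euclidean metric.

\begin{proposition}\label{prop:glue}
There are a smooth symmetric tensor $G$ on $M$, a number $s_*\in(0,\delta/2)$, and an admissible map $v$ which is an injective immersion of $\{0<d\leq2s_*\}$ into $\R^k\setminus\{0\}$, such that
\[
G>0\ \text{ in }M^\circ,\qquad \Div T(G)=0\ \text{ in }M,\qquad G=v^*g_E\ \text{ on }\{d\leq2s_*\}.
\]
\end{proposition}

\begin{proof}
Let $v$ be given by Lemma \ref{lem:collar}, with $\eta$ to be chosen, and put $G_0=v^*g_E$.
By \eqref{eq:stress}, $\Div T(G_0)=0$ in the collar.
Also $T(G_0)\nu=-\frac12\beta\nu$ on $\p M$.
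Along $\p M_s$ define
\[
\vartheta_s=\big(T(G_0)-T(G_1)\big)\nu_s.
\]
For $K\in\K$, applying \eqref{eq:green} on $\{0\leq d\leq s\}$ gives
\[
\int_{\p M_s}\gen{\vartheta_s,K}=-\frac12\int_{\p M}(\beta-b)\gen{K,\nu}=0.
\]
Moreover $\|\vartheta_s\|_{C^1}\leq C\eta+C_vs$, where $C$ does not depend on $v$.
By Lemma \ref{lem:traction} there are tensors $A_s$ on $M_s$, smooth in $(s,x)$, with
\[
\Div A_s=0,\qquad A_s\nu_s=\vartheta_s,\qquad \|A_s\|_{C^0}\leq C\eta+C_vs.
\]
Choose first $\eta$ and then $s_2<\min(s_0,s_1)$ so small that $G^{(s)}=G_1+T^{-1}A_s$ is positive definite on $M_s$ for $0<s\leq s_2$.

Let $\widehat G^{(s)}$ equal $G_0$ on $\{d<s\}$ and $G^{(s)}$ on $M_s$.
This tensor is positive definite in $M^\circ$ and may jump across $\p M_s$.
However, $T(\widehat G^{(s)})\nu_s$ has the same value from both sides.
So $\Div T(\widehat G^{(s)})=0$ in the sense of distributions.

We remove the jump by averaging over its position.
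Put $s_*=s_2/4$, choose $0\leq\omega\in C_c^\infty(2s_*,s_2)$ with integral one, and set $G=\int\omega(s)\widehat G^{(s)}\,ds$.
Explicitly,
\[
G(x)=G_0(x)\int_{d(x)}^\infty\omega(s)\,ds+\int_0^{d(x)}\omega(s)\,G^{(s)}(x)\,ds.
\]
This formula shows that $G$ is smooth and equals $G_0$ on $\{d\leq2s_*\}$.
Positivity and the conservation law are preserved by the averaging.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Proposition \ref{prop:constancy}, it remains to construct the map when $M$ carries no Pohozaev field.
Let $G$, $v$ and $s_*$ be as in Proposition \ref{prop:glue}.

Let $j$ be an embedding of $M$ into a Euclidean space.
Let $\chi$ be a smooth function equal to $1$ on $\{d\leq2s_*\}$ and supported in $\{d<\delta\}$.
Let $\psi\geq0$ be a smooth function whose zero set is exactly $\{d\leq s_*\}$.
Define
\[
u=(\chi v,\ \psi,\ \psi j):M\to\R^L.
\]
The last two components give an injective immersion of $\{d>s_*\}$, and the first does so on $\{0<d\leq s_*\}$.
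The component $\psi$ separates these two regions.
Also $u^{-1}(0)=\p M$.
Hence $Z=u(M^\circ)$ is a properly embedded submanifold of $\R^L\setminus\{0\}$.

The tensor $G-u^*g_E$ is supported in the compact set $\{d\geq s_*\}$.
Define an inner product on $T\R^L|_Z$ by using $G$ on $TZ$ and $g_E$ on the Euclidean normal bundle, and declaring the two orthogonal.
It agrees with $g_E$ outside a compact subset of $Z$.
By a partition of unity it extends to a smooth metric $h_0$ on $\R^L$ which equals $g_E$ outside a compact subset of $\R^L\setminus\{0\}$.
By construction $u^*h_0=G$.

Let $\tau_0$ be the tension field of $u$ with respect to $h_0$.
Near $\p M$ we have $u=(v,0,0)$, and $h_0$ is Euclidean near $0$.
So $\tau_0$ has compact support in $M^\circ$.
By \eqref{eq:stress} and $\Div T(G)=0$, the field $\tau_0$ is $h_0$-normal to $Z$.
Using a tubular neighborhood of $Z$, we can therefore choose $f\in C_c^\infty(\R^L\setminus\{0\})$ with
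\[
f=0\quad\text{and}\quad\nabla^{h_0}f=\frac{\tau_0}{|du|_{h_0}^2}\qquad\text{along }Z.
\]
The tension field of $u$ with respect to $h=e^{2f}h_0$ is
\[
\tau_0+2\,du\big(\nabla(f\circ u)\big)-|du|_{h_0}^2\nabla^{h_0}f=0.
\]
Thus $u$ is harmonic.
Finally, regard a large ball containing $u(M)$ as a subset of $\mathbb S^L$, and extend $h$ from that ball to the sphere.
\qed

\section{Examples}\label{sec:examples}

\subsection{Manifolds with the constancy property}

In $\R^n$ the field $X=x+Bx$, with $B$ skew-symmetric, has $S(X)=\frac{n-2}{2}g$.
So every domain on whose boundary $\gen{x+Bx,\nu}\geq0$ has the constancy property.
This includes the domains starshaped with respect to a dilation combined with a rotation considered in \cite{FR}.

Next let $M\subset\R^n$ be a domain of revolution whose meridian section is compact and convex.
Let $(\rho_0,z_0)$ be a point of the section where $\rho$ is smallest.
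The field $X=(\rho-\rho_0)\p_\rho+(z-z_0)\p_z$ points outward by convexity.
The eigenvalues of $e(X)$ are $1$, twice, and $1-\rho_0/\rho\in[0,1)$, with multiplicity $n-2$.
Hence $S(X)\geq0$, and these solid tori have the constancy property although the vases of Corollary \ref{cor:ball} do not.

For rotationally symmetric metrics the criterion is explicit.

\begin{corollary}
A ball with smooth metric $dr^2+\phi(r)^2g_{\mathbb S^{n-1}}$, $0\leq r\leq R$, has the constancy property if and only if $\phi'\geq0$ on $[0,R]$.
\end{corollary}

\begin{proof}
If $\phi'\geq0$, then $X=\phi\,\p_r$ has $S(X)=\frac{n-2}{2}\phi'g$ and is a Pohozaev field.
Conversely, averaging a Pohozaev field over $O(n)$ gives one of the form $f(r)\p_r$ with $f(R)>0$.
For it, $S(X)\geq0$ reads
\[
-(n-3)f\phi'/\phi\leq f'\leq(n-1)f\phi'/\phi.
\]
Thus $|f'|\leq C|f|$ locally on $(0,R]$, so $f>0$ there.
Comparing the two outer terms gives $\phi'\geq0$.
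\end{proof}

\subsection{Proof of Theorem \ref{thm:vase}}

Suppose that $M$ carries a Pohozaev field.
After averaging over $O(n-1)$ it has the form $X=a\,\p_\rho+c\,\p_z$, with $a$ and $c$ functions of $\zeta=\rho+iz$.
Put $W=a+ic$.
The tensor $e(X)$ consists of the planar block $e'$ of $(a,c)$ and the eigenvalue $a/\rho$, with multiplicity $n-2$.
The trace free part of $e'$ has operator norm $|\p_{\bar\zeta}W|$.
So the planar block of $S(X)\geq0$ says that
\begin{equation}\label{eq:dbar}
|\p_{\bar\zeta}W|\leq\frac{n-2}{2\rho}\,\Re W.
\end{equation}
In particular $\Re W\geq0$.
We show that $W=0$, which contradicts Assumptions \ref{ass}(iii).

Let $\zeta_0$ be the boundary point in the statement.
Let $D$ be a small smooth simply connected subdomain of the meridian section, sharing with it a boundary arc $\gamma$ around $\zeta_0$.
Since $W\in BD(D)$, we have $W\in L^2(D)$.
By \eqref{eq:dbar}, $\p_{\bar\zeta}W=qW$ with $q$ bounded.

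We apply the similarity principle \cite{Ve}.
Solve $\p_{\bar\zeta}\kappa=q$ with $\kappa$ H\"older continuous on $\overline D$ and real on $\p D$, by adding a holomorphic function to the Cauchy transform of $q$.
Then $F=e^{-\kappa}W$ is holomorphic.
Suppose that $F\not\equiv0$.
Near a zero of $F$ the function $\Re(e^\kappa F)$ would take negative values, so $F$ has no zeros.
We may thus choose a branch $\theta=\arg F$ with $|\theta+\Im\kappa|\leq\pi/2$.
Since $\theta$ is bounded, $F$ has finite nonzero nontangential limits almost everywhere on $\p D$.
By fact (b) of Section \ref{sec:prelim}, the limits of $e^\kappa F$ agree with the trace of $W$.

Parametrize $\gamma$ by arclength $t$, increasing with $z$, with $t=0$ at $\zeta_0$.
Write $\nu=-e^{i\alpha(t)}$ with $\alpha(0)=0$.
Concavity means that $\alpha'(0)>0$.
For almost every small $t$, Assumptions \ref{ass}(ii) and $\Re W\geq0$ give
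\[
\cos(\theta-\alpha)\leq0,\qquad|\theta|\leq\pi/2.
\]
It follows that $\theta=-\frac\pi2\operatorname{sgn}t+O(|t|)$ on $\gamma$.
On the other hand, $\arg(\zeta-\zeta_0)=\frac\pi2\operatorname{sgn}t+O(|t|)$ on $\gamma$.
Therefore $\arg\big((\zeta-\zeta_0)F\big)$ is a bounded harmonic function on $D$ whose boundary values near $\zeta_0$ are $O(|t|)$.

Transplant this function to a half-plane by a conformal map, which is smooth up to $\gamma$.
The conjugate Poisson formula shows that its harmonic conjugate is bounded in a nontangential sector at $\zeta_0$.
That is, $\log|(\zeta-\zeta_0)F|$ is bounded in the sector.
Hence $|W|\geq c_0/|\zeta-\zeta_0|$ there for some $c_0>0$, contradicting $W\in L^2(D)$.

Thus $W=0$ on $D$.
The meridian section is connected, so \eqref{eq:dbar} and the similarity principle give $W=0$ everywhere.
Theorem \ref{thm:main} completes the proof.
\qed

\subsection{Proof of Theorem \ref{thm:hadamard}}

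Let $\triangle\subset\R^2$ be an open equilateral triangle of side $10$ with vertices $p_1,p_2,p_3$.
Cut the plane along the three rays from the vertices pointing away from the center, and insert a quarter-plane into each cut.
This gives a flat surface $P_0$ with three cone points of angle $5\pi/2$.

Near each cone point the metric is $dr^2+(\frac54r)^2d\theta^2$.
For small $\varepsilon>0$, replace $\frac54r$ for $r<\varepsilon$ by a smooth convex increasing function which equals $r-r_1$ near its zero $r_1<0$.
The result is a smooth complete plane $P_\varepsilon$ of nonpositive curvature.
We show that $P_\varepsilon\times\R$ has the required property when $\varepsilon$ is small.

Let $t$ be the coordinate on $\R$.
Let $D$ be the open $1$-neighborhood of $\triangle$ in $P_0$, and put
\[
E=(D\setminus\{p_1,p_2,p_3\})\times(-1,1).
\]
Let $E_\varepsilon$ be the part of $E$ at distance greater than $\varepsilon$ from the three singular lines.
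It is also a subset of $P_\varepsilon\times\R$, and we let $Q$ be its closure there.
The holonomy of $E_\varepsilon$ contains quarter turns about distinct vertical axes.
So the only Killing fields on $E_\varepsilon$ are the multiples of $\p_t$.

We use two consequences of $S(X)\geq0$ in flat three-dimensional regions.
First, $e(X)=(\tr S(X))g-S(X)\geq0$ by \eqref{eq:inverse}.
Hence $X$ is locally bounded, and on convex regions it is monotone:
\begin{equation}\label{eq:mono}
\gen{X(x)-X(y),x-y}\geq0\quad\text{at Lebesgue points }x,y.
\end{equation}
Second, apply \eqref{eq:green} on a Euclidean annulus to $A=T(|x|^{-4}d|x|\otimes d|x|)$, which is divergence free by \eqref{eq:stress}.
This gives, for concentric balls,
\begin{equation}\label{eq:doubling}
\int_{B_{r'}}\Div X\leq\Big(\frac{r'}{r}\Big)^4\int_{B_r}\Div X,\qquad r<r'.
\end{equation}
Fix a ball $U$ with closure in $\triangle\times(-\frac14,\frac14)$.

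\medskip
\noindent\textit{Claim.}
If $\varepsilon$ is small, every locally integrable $X$ on $E_\varepsilon$ with $S(X)\geq0$ has $\Div X=0$ on $U$.

\begin{proof}[Proof of the Claim]
Otherwise there are $\varepsilon_j\to0$ and such fields $X_j$ with $\int_U\Div X_j=1$.
By \eqref{eq:doubling} and chains of balls, the measures $e(X_j)$ are bounded on each compact subset of $E$.
By fact (a) of Section \ref{sec:prelim}, after subtracting multiples of $\p_t$, a subsequence converges in $L^1_{loc}(E)$.
The limit $X$ satisfies $S(X)\geq0$, and $\Div X$ has mass at least $1$ on $\overline U$.

We show that $X$ is bounded near the singular lines for $|t|\leq\frac34$.
Let $x$ be a Lebesgue point in this range, within distance $\frac1{100}$ of a singular line.
Let $e$ be a unit vector whose $t$-component is at most $\frac12$ in absolute value, and such that the segment $x+se$, $|s|\leq\frac1{10}$, misses the line.
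Both endpoints of the segment lie in a fixed compact subset of $E$, near which $|X|\leq C$.
Applying \eqref{eq:mono} in a thin convex neighborhood of the segment gives $|\gen{X(x),e}|\leq C$.
Almost every direction with $t$-component in $[-\frac12,\frac12]$ is allowed, so $|X(x)|\leq C'$.

Now convolve $X$ in the variable $t$ with a smooth probability density supported in $(-\frac14,\frac14)$.
Write the result, for $|t|<\frac12$, as $Y+w\,\p_t$ with $Y$ horizontal.
It still satisfies $S\geq0$, and its divergence has positive mass on $\triangle\times(-\frac12,\frac12)$.
In addition, $\p_tw$ is now bounded near the singular lines.

Fix $t$, and let $e'$ be the planar strain of $Y=Y(\cdot,t)$.
The horizontal block of $S\geq0$ bounds the trace free part of $e'$ by $\frac12\p_tw$.
Rescale the cone at $p_i$ and consider $Y_\lambda(y)=Y(\lambda y)$, identifying tangent planes along rays.
These fields are uniformly bounded, and their trace free strain is $O(\lambda)$.
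So every weak-$*$ limit as $\lambda\to0$ is a bounded holomorphic vector field on the whole punctured cone.
Write the cone metric as $|\zeta|^{1/2}|d\zeta|^2$ and the limit as $F(\zeta)\p_\zeta$.
Then $|F|\leq C|\zeta|^{-1/4}$ on $\mathbb C\setminus\{0\}$, so every Laurent coefficient of $F$ vanishes.
Hence $Y_\lambda\to0$ weakly-$*$.

The field $Y$ is monotone on $\triangle$.
Let $x\in\triangle$ be a Lebesgue point of $Y$, and let $B$ be a disc in the open tangent sector of $\triangle$ at $p_i$.
Average the inequality $\gen{Y(x)-Y(y),x-y}\geq0$ over $y\in p_i+\lambda B$ and let $\lambda\to0$.
This gives
\[
\gen{Y(x),x-p_i}\geq0,\qquad i=1,2,3.
\]
A positive combination of the three vectors $x-p_i$ vanishes, so $Y(x)=0$.
Thus $e'=0$ on $\triangle\times(-\frac12,\frac12)$.
The vertical entry of $S\geq0$ is then $-\frac12\p_tw\geq0$, while the divergence is $\p_tw\geq0$.
So the divergence vanishes there, a contradiction.
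\end{proof}

Fix $\varepsilon$ as in the Claim.
Let $M\subset P_\varepsilon\times\R$ be a smooth compact connected domain containing $Q$, and suppose that $X$ is a Pohozaev field on $M$.
By the Claim and \eqref{eq:doubling}, $\Div X=0$ on $E_\varepsilon$.
Then $e(X)=0$ there, so $X=c\,\p_t$ on $E_\varepsilon$ for a constant $c$.
Lemma \ref{lem:ucp}, applied to $X-c\,\p_t$, gives $X=c\,\p_t$ on $M$.
Hence $\int_{\p M}\gen{X,\nu}=0$, contrary to Assumptions \ref{ass}(iii).
Theorem \ref{thm:main} completes the proof.
\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:traction}]
For $s<\delta$ the manifold $M_s$ is connected.
A Killing field on it is determined by its one-jet at a point.
So the dimension of the space of Killing fields of $M_s$ is bounded and nondecreasing in $s$, hence constant on some interval $(0,s_0]$.
Every Killing field of $M_s$, $0<s\leq s_0$, therefore extends to $M^\circ$.
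It extends smoothly to $\p M$ as well, because its one-jet solves a linear ordinary differential equation along the normal geodesics.
Thus the Killing fields of $M_s$ are exactly the restrictions of elements of $\K$, for all $s\in[0,s_0]$.

We look for $A$ in the form $e(Y)$.
Let $\pi_s$ be the $L^2(M_s)$ projection onto $\K$, and consider
\[
(Y,K)\longmapsto\big(-\Div e(Y)+K,\ e(Y)\nu_s,\ \pi_sY\big).
\]
By Korn's inequality in $H^1$, the Lax--Milgram theorem and elliptic regularity for the traction problem \cite{ADN}, this is an isomorphism
\[
W^{m+2,p}(M_s)\times\K\longrightarrow W^{m,p}(M_s)\times W^{m+1-1/p,\,p}(\p M_s)\times\K
\]
for every $m\geq0$.
Let $(Y,K)$ be the preimage of $(f,\vartheta,0)$.
Pairing the equation with $K$ and using the compatibility condition gives $K=0$.
So $A=e(Y)$ solves the problem.

Pull back by a smooth family of diffeomorphisms $M\to M_s$.
The isomorphisms then act between fixed spaces and depend smoothly on $s\in[0,s_0]$, and so do their inverses.
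This gives the smooth dependence on $s$ and, since $W^{1,p}\subset C^0$, the uniform estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ucp}]
By connectedness it suffices to prove the following.
If $B_{2r_0}$ is a small geodesic ball with closure in $M^\circ$, and $X=0$ on the concentric ball $B_{r_0}$, then $X=0$ on $B_{2r_0}$.

For $r_0\leq r\leq2r_0$ put $m(r)=\int_{B_r}|X|$.
Let $G\geq0$ be smooth and equal to $dr\otimes dr$ outside $B_{r_0/2}$.
Applying \eqref{eq:green} on $B_r$ with $A=T(G)$ gives
\[
0\leq\int_{B_r}\gen{G,S(X)}=-\int_{B_r}\gen{\Div T(G),X}-\frac12\int_{B_r}\Div X.
\]
Hence $\int_{B_r}|e(X)|\leq C\int_{B_r}\Div X\leq Cm(r)$.
The trace inequality holds with a uniform constant for $r\in[r_0,2r_0]$.
So for almost every such $r$,
\[
m'(r)=\int_{\p B_r}|X|\leq C\Big(m(r)+\int_{B_r}|e(X)|\Big)\leq Cm(r).
\]
Since $m(r_0)=0$, Gronwall's inequality gives $m(2r_0)=0$.
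\end{proof}

\end{document}
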